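\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Nodal sets and Ricci curvature]{Nodal sets and Ricci curvature: counterexamples to unique continuation on Ricci limit spaces and to Simon's conjecture.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a limit of closed manifolds with Ricci curvature bounded from below on which a non-zero Laplace eigenfunction vanishes on an open set. Thus weak unique continuation fails on $\mathrm{RCD}$ spaces. The main step is a counterexample, in every dimension $n\ge10$, to Simon's conjecture that $-\Delta+V$ has the unique continuation property when $V$ is in the Kato class. We also show that the scale invariant form of Nadirashvili's conjecture fails on a complete manifold with non-negative Ricci curvature.
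\end{abstract}
\maketitle

\section{Introduction.}

Let $M$ be a closed Riemannian manifold and let $\Delta\varphi+\lambda\varphi=0$ on $M$. Donnelly and Fefferman \cite{DF} proved that for every ball $B$ of radius $r$
\begin{equation}\label{eq:DF}
\sup_M|\varphi|\le e^{C(M,r)(1+\sqrt\lambda)}\sup_B|\varphi|.
\end{equation}
Quantitative unique continuation of this kind underlies Logunov's proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture \cite{L2}, and his polynomial upper bound \cite{L1}. The other basic tools of the subject, such as the Harnack inequality and the density of the zero set, need only a lower bound for the Ricci curvature. We show that such a bound gives no unique continuation at all.

\begin{theorem}\label{th:Ricci}
Let $d\ge12$. There are closed $d$-dimensional manifolds $M_i$ with $\Ric\ge-(d-1)$, converging in the measured Gromov--Hausdorff sense to a compact space $X$, such that a non-zero Laplace eigenfunction of $X$ vanishes on a non-empty open set.

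Moreover, there are eigenfunctions $\varphi_i$ on $M_i$ with bounded eigenvalues, and balls $B_i\subset M_i$ of a fixed radius, such that
$$\sup_{M_i}|\varphi_i|=1,\qquad \sup_{B_i}|\varphi_i|\to0 .$$
\end{theorem}

The space $X$ is a torus of dimension $d-2$ with a H\"older continuous conformally flat metric and a positive H\"older continuous density. Like every such limit, it is an $\mathrm{RCD}(-(d-1),d)$ space. Multiplying the eigenfunction by $e^{\sqrt\lambda\,\tau}$ gives a harmonic function on $X\times\R$ whose zero set has interior points. The second assertion says that \eqref{eq:DF} fails with any factor that depends only on $\lambda$, $r$, the dimension, the diameter and a lower Ricci bound.

Nadirashvili's conjecture, as proved in \cite{L2}, says that a harmonic function $h$ in $\R^d$ with $h(o)=0$ satisfies $H^{d-1}(\{h=0\}\cap B(o,\rho))\ge c\Vol B(o,\rho)/\rho$. This does not extend to non-negative Ricci curvature either.

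\begin{theorem}\label{th:Nad}
There are a complete $11$-dimensional manifold with $\Ric\ge0$, a point $o$ and a harmonic function $h$ with $h(o)=0$ such that
$$H^{10}(\{h=0\}\cap B(o,\rho))\le C\rho^{-1/2}\,\frac{\Vol B(o,\rho)}{\rho}\qquad\text{for all }\rho\ge1.$$
\end{theorem}

Theorem \ref{th:Nad} is a short explicit example. Theorem \ref{th:Ricci} is deduced from a result on Schr\"odinger operators, whose proof takes up Sections \ref{sec:lattice}--\ref{sec:correction}. Write $\T^n=(\R/2\pi\Z)^n$.

\begin{theorem}\label{th:Kato}
Let $n\ge10$ and $1\le p<\frac{n-1}{8}$. There are real functions $V$ and $u\in C^1(\T^n)$ and a number $\gamma>0$ such that $u\not\equiv0$, $u$ vanishes on a non-empty open set, $\Delta u=Vu\in L^\infty$, and
\begin{equation}\label{eq:Morrey}
\Big(\frac1{|B|}\int_B|V|^p\Big)^{1/p}\le Cr^{\gamma-2}\qquad\text{for all balls $B$ of radius }r\le1.
\end{equation}
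\end{theorem}

Summing over dyadic annuli, we get from \eqref{eq:Morrey} that
$$\sup_z\int_{|z-y|<r}\frac{|V(y)|}{|z-y|^{n-2}}\,dy\le Cr^\gamma .$$
Hence $V$ is in the Kato class. Simon \cite{Si} conjectured in 1982 that unique continuation holds for all potentials that are locally in this class. Theorem \ref{th:Kato}, lifted to $\R^n$, disproves the conjecture for $n\ge10$.

Sawyer \cite{Sa} proved Simon's conjecture for $n\le3$, and Fabes, Garofalo and Lin \cite{FGL} treated radial potentials. Unique continuation holds for $V\in L^{n/2}$ by the theorem of Jerison and Kenig \cite{JK}. Under \eqref{eq:Morrey} it holds for $p>\frac{n-1}2$ by Chanillo and Sawyer \cite{CS}, and for $p>\frac{n-2}{2}$, $n\ge4$, by Wolff \cite{Wo}. So the critical exponent $p$ grows linearly with $n$. The counterexamples of Kenig and Nadirashvili \cite{KN} and of Koch and Tataru \cite{KT} concern the spaces $L^p$, $p<n/2$, which are supercritical with respect to scaling. Condition \eqref{eq:Morrey} is subcritical.

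For $\mathrm{RCD}$ spaces the closest work is by Deng and Zhao \cite{DZ}. They proved weak unique continuation for harmonic functions when the dimension parameter is two, and found harmonic functions that vanish to infinite order at a single point when it is at least four. To our knowledge, the possibility of vanishing on an open set had remained open. In the Euclidean space, the estimate of \cite{L2} was recently made sharp in terms of the doubling index by Wang \cite{Wa}. The upper bound in Yau's conjecture for smooth metrics is disproved in the preprints \cite{O}. Those examples have a fixed smooth metric, for which \eqref{eq:DF} holds.

Several ideas below come from elsewhere. Passing through a sequence of modes with faster and faster decay goes back to Pli\'s \cite{P}; see also Meshkov \cite{Me}. Exponential sums that concentrate on a lattice are used as counterexamples in Fourier restriction theory \cite{IR,LR}. Carron, Mondello and Tewodrose \cite{CMT} removed negative curvature of Kato class by a time change, using formulas of Sturm \cite{St}. The passage from weights to collapsing warped products is in Lott \cite{Lo}. The manifold in Theorem \ref{th:Nad} belongs to the family of Nabonnand and Wei \cite{We}; eigenfunctions on spaces of this type were studied in \cite{DHPW}. The new point is that a mode concentrated on a lattice can be switched on and off by a potential that is small at every scale.

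We do not settle Simon's conjecture for $4\le n\le9$. Our manifolds collapse, so the non-collapsed case and the case of Alexandrov spaces are not affected. We also do not decide whether the lower bound in Yau's conjecture is uniform under a lower Ricci bound.

Apart from standard elliptic theory, we use \eqref{eq:squares}, \eqref{eq:Bourgain} and the two facts quoted at the start of Section \ref{sec:Ricci}.

\section{Eigenfunctions concentrated on a lattice.}\label{sec:lattice}

Put $m=n-1\ge9$. Let $\nu_k(\mu)$ be the number of $\xi\in\Z^k$ with $|\xi|^2=\mu$. It is classical \cite{G} that
\begin{equation}\label{eq:squares}
c_k\mu^{k/2-1}\le\nu_k(\mu)\le C_k\mu^{k/2-1}\qquad(k\ge5,\ \mu=1,2,\dots).
\end{equation}
Bourgain \cite{B} proved (see also \cite[Theorem 2.2]{BD}) that if $\Delta f+L^2f=0$ on $\T^m$, $L\ge1$, then for every $\eta>0$
\begin{equation}\label{eq:Bourgain}
\|f\|_{2m/(m-1)}\le C_\eta L^\eta\|f\|_2 .
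\end{equation}
In this section the measure of $\T^m$ is normalized to be one. For a positive integer $L$ consider the real eigenfunction
$$Y_L(y)=\frac1{\nu_m(L^2)}\sum_{\xi\in\Z^m,\ |\xi|=L}e^{i\xi\cdot y}.$$
It equals $1$ at the origin, while its $L^2$ norm is only of order $L^{1-m/2}$.

\begin{lemma}\label{le:Y}
\textup{(a)} For every $\eta>0$ and all large $L$, the set $\{|Y_L|\ge L^{-m}\}$ has measure at least $L^{-\eta}$.

\textup{(b)} For every integer $R\ge1$ there are $c_0\in(0,1)$ and $C$ such that, for all large $L$ and $|y|\le3c_0/L$, the matrix
$$\big(L^{-l-l'}\partial_1^{l+l'}Y_L(y)\big)_{0\le l,l'<R}$$
has an inverse of norm at most $C$.
\end{lemma}

\begin{proof}
Let $A=\{|Y_L|\ge\frac12\|Y_L\|_2\}$. By H\"older's inequality
$$\tfrac34\|Y_L\|_2^2\le\int_AY_L^2\le|A|^{1/m}\|Y_L\|_{2m/(m-1)}^2 .$$
Now (a) follows from \eqref{eq:Bourgain} and \eqref{eq:squares}.

At $y=0$ the matrix in (b) is $\mathcal D\mathcal H\mathcal D$, where $\mathcal D=\operatorname{diag}(i^l)$ is unitary and $\mathcal H_{ll'}$ is the mean of $(\xi_1/L)^{l+l'}$ over the lattice points with $|\xi|=L$. Let $\pi$ be a real polynomial of degree less than $R$ whose coefficients form a unit vector. The set $\{|\pi|<a\}\cap[-1,1]$ consists of at most $R$ intervals, and their total length tends to zero with $a$, uniformly in $\pi$. By \eqref{eq:squares} for $k=m-1$ and $k=m$, each value of $\xi_1$ is taken by a proportion at most $C/L$ of the lattice points. So there is $a=a(m,R)>0$ such that, for large $L$, $|\pi(\xi_1/L)|\ge a$ for at least half of them. Thus $\mathcal H\ge a^2/2$. When we move from $0$ to $y$, each entry of the matrix changes by at most $L|y|$, and (b) follows.
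\end{proof}

\section{A harmonic function that can be switched off.}\label{sec:block}

\textbf{Heuristics.} We want to pass through harmonic functions $e^{-Nt}Y(x)$, $x\in\T^m$, in such a way that $N$ becomes infinite in finite time. If $N$ grows by $\kappa$ during a time $1/\kappa$, this requires $\kappa\gg\sqrt N$. An evenly spread potential that makes such a transition has size $N\kappa$, and it is not even integrable. Take instead $Y(x)=Y_L(qx)$ with $N=qL$. A proportion $L^{-2}$ of its $L^2$ mass lies within $1/N$ of a lattice, on a set of measure $L^{-m}$. A potential of size $N\kappa L^2$ on this set has the same effect. It is small at the scale $1/N$ if $\kappa L^2\ll N$, which allows $L$ to be almost $N^{1/4}$. Its mean value is then less than $N^2L^{-m}$, and this is bounded when $m>8$.

\textbf{Notations.} We fix the parameters in the following order. Choose $\delta\in(0,\frac1{100})$ so that
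\begin{equation}\label{eq:delta}
2p+\delta\le m\big(\tfrac14-2\delta\big).
\end{equation}
Put $K=3n+2$, take an integer $R\ge(8n+8)/\delta$, and put $\varepsilon=\delta/(8R)$. Let $c_0$ be given by Lemma \ref{le:Y}(b). The number $T\in(0,1)$ is chosen last and is as small as needed. Until it is fixed at the end of Section \ref{sec:correction}, the constants $c,C$ depend neither on $T$ nor on the index $j$ below, and $o(1)$ tends to zero uniformly as $T\to0$.

Points are written as $z=(x,t)$ with $x\in\T^m$. For $0\le t<T$ put
$$N(t)=(T-t)^{-\frac1{2\delta}},\quad \kappa=N^{\frac12+\delta},\quad \Phi(t)=\int_0^tN,\quad s(t)=\int_0^t\kappa .$$
Then $N'=\kappa^2/(2\delta)$, and $s\to\infty$ as $t\to T$. Note that $N\ge T^{-1/(2\delta)}$ is large everywhere. For $j=0,1,\dots$ define $t_j$ by $s(t_j)=j$. With $[\,\cdot\,]$ denoting the integer part, put
$$L_j=\big[N(t_j)^{\frac14-2\delta}\big],\quad q_j=\big[N(t_j)/L_j\big],\quad N_j=q_jL_j,\quad \Lambda_j=\tfrac{2\pi}{q_j}\Z^m,$$
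$$E_j(t)=\exp\big(-\Phi(t_j)-N_j(t-t_j)\big).$$
For $|s(t)-j|\le2$ we have $|t-t_j|\le C/\kappa$ and $|N(t)-N_j|\le C\kappa$. Hence on this interval
\begin{equation}\label{eq:scales}
N=(1+o(1))N_j,\qquad c\le E_je^{\Phi}\le C,\qquad N\kappa\le CN^{-3\delta}q_j^2 .
\end{equation}

Fix a smooth even function $0\le\zeta\le1$ that equals $1$ on $[-\frac12,\frac12]$, is positive exactly on $(-\frac34,\frac34)$, and equals $\exp(-1/(\frac34-|s|))$ near the ends of this interval. Then $|\zeta^{(l)}|\le C_{l,\eta}\zeta^{1-\eta}$ for all $l$ and all $\eta\in(0,1)$. Put $\zeta_j(t)=\zeta(s(t)-j)$. Taking $\eta=\delta/(2K+6)$ and using $|s^{(l)}|\le C_l\kappa^l$, we get
\begin{equation}\label{eq:zeta}
|\partial_t^l\zeta_j|\le C_l\kappa^l\min\big(1,\ N^{\delta/2}(\zeta_j+N^{-K-3})\big).
\end{equation}

The next lemma cuts off the harmonic function $E_j(t)Y_{L_j}(q_jx)$ in time and moves almost all of the error to a neighborhood of $\Lambda_j$. Here and below $\partial_1=\partial/\partial x_1$.

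\begin{lemma}\label{le:block}
There are real smooth functions $H_j$ on $\T^m\times[0,T)$ that are $\Lambda_j$-periodic in $x$, vanish for $|s-j|\ge\frac34$, and have the following properties.
\begin{itemize}
\item[(i)] $H_j=E_jY_{L_j}(q_jx)$ for $|s-j|\le\frac12$.
\item[(ii)] $|\partial^\beta H_j|\le C_\beta N^{|\beta|}e^{-\Phi}$ for all derivatives in $(x,t)$.
\item[(iii)] Where $\zeta_j\ge N^{-K}$,
$$\big|\partial_1^l\big(H_j-\zeta_jE_jY_{L_j}(q_jx)\big)\big|\le C_lN^{l-2\delta}\zeta_jE_j .$$
\item[(iv)] $|\partial_1^l\Delta H_j|\le C_lN^le^{-\Phi}\big(N^{-K-1}+N^{2-5\delta/2}\zeta_j\one_{\{\dist(x,\Lambda_j)\le c_0/N_j\}}\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $L=L_j$, $q=q_j$, $\nu=\nu_m(L^2)$. Fix a real radial function $\chi\in C_c^\infty(B(0,c_0))$ on $\R^m$ whose Fourier transform $\hat\chi(\xi)=\int\chi(y)e^{-i\xi\cdot y}dy$ equals $1$ on the unit sphere. A multiple of a non-negative bump will do, since $c_0<1$. By Poisson's formula
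$$S(x):=\frac1\nu\sum_{\xi\in\Z^m}\hat\chi(\xi/L)e^{iq\xi\cdot x}=\frac{(2\pi L)^m}{\nu}\sum_{y\in\Lambda_j}\chi(N_j(x-y)).$$
So $S$ is supported within $c_0/N_j$ of $\Lambda_j$, and $|\partial^\beta S|\le C_\beta L^2N_j^{|\beta|}$. Put $Z_0(x)=Y_L(qx)$ and
$$Z_k(x)=-\frac1\nu\sum_{|\xi|\ne L}\frac{\hat\chi(\xi/L)\,e^{iq\xi\cdot x}}{q^{2k}(|\xi|^2-L^2)^k},\qquad k\ge1.$$
These functions are real, and for $\mathcal L=\Delta_x+N_j^2$ we have
$$\mathcal LZ_0=0,\qquad \mathcal LZ_1=S-Z_0,\qquad \mathcal LZ_{k+1}=-Z_k\quad(k\ge1).$$
Clearly $|\partial^\beta Z_0|\le N_j^{|\beta|}$. For $k\ge1$ we group the terms by $\mu=|\xi|^2$ and use \eqref{eq:squares} and the rapid decay of $\hat\chi$:
\begin{equation}\label{eq:Z}
|\partial^\beta Z_k|\le C_\beta\frac{N_j^{|\beta|}}{q^{2k}}\sum_{\mu\ge0,\ \mu\ne L^2}\frac{(1+\mu/L^2)^{-1}}{|\mu-L^2|}\le C_\beta\frac{N_j^{|\beta|}}{q^{2k}}\log N_j .
\end{equation}

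Let $D=\partial_t^2-N_j^2$, so that $\Delta=D+\mathcal L$. Let $a=\zeta_jE_j$, fix an integer $I\ge(K+3)/(3\delta)$, and define
$$H_j=\sum_{k=0}^I(D^ka)(t)\,Z_k(x).$$
The sum for $\Delta H_j$ telescopes:
\begin{equation}\label{eq:tele}
\Delta H_j=(Da)\,S+(D^{I+1}a)\,Z_I .
\end{equation}
We have $D^ka=E_j(\partial_t^2-2N_j\partial_t)^k\zeta_j$. This gives (i). By \eqref{eq:zeta} it also gives
$$|\partial_t^lD^ka|\le C_lN^l(N\kappa)^kE_j,\qquad |D^ka|\le C(N\kappa)^kN^{\delta/2}(\zeta_j+N^{-K-3})E_j .$$
Since $N\kappa/q^2\le CN^{-3\delta}$, these bounds and \eqref{eq:Z} imply (ii) and (iii).

Finally, $N\kappa L^2\le CN^{2-3\delta}$. So the first term in \eqref{eq:tele} is at most $CN^{2-5\delta/2}(\zeta_j+N^{-K-3})E_j$ on the support of $S$. The second term is at most $CN\kappa N^{-3\delta I}E_j\log N\le CN^{-K-1}E_j$. Each derivative $\partial_1$ costs a factor $CN$. This proves (iv).
\end{proof}

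\section{A random superposition.}\label{sec:random}

We would like to take $U=\sum H_j$ and $V=\Delta U/U$. The difficulty is that $U$ may be small where $\Delta U$ is not. In this section we use random coefficients to make this rare at a scale slightly below the wavelength. In the next section we deal with the set that remains.

Let $P_j=[N_j^{\delta/4}]$. For $j\ge0$, $1\le\alpha\le P_j$ and $0\le l<R$, take independent random variables $x_{j\alpha}$, uniform on $\T^m$, and $A_{j\alpha l}$, uniform on $[-1,1]$. Define
$$U(x,t)=\sum_{j,\alpha,l}A_{j\alpha l}\,N_j^{-l}\,\partial_1^lH_j(x-x_{j\alpha},t).$$
For each $t$ at most two indices $j$ contribute. Let $\Gamma_j(a)$ be the closed $(ac_0/N_j)$-neighborhood of $\bigcup_\alpha(x_{j\alpha}+\Lambda_j)$ in $\T^m$. By Lemma \ref{le:block}, for every outcome and small $T$,
\begin{align}
|\partial^\beta U|&\le C_\beta N^{|\beta|+\delta/4}e^{-\Phi},\label{eq:U}\\
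|\Delta U|&\le e^{-\Phi}\Big(N^{-K}+N^{2-2\delta}\sum_j\zeta_j\one_{\Gamma_j(1)}\Big).\label{eq:DU}
\end{align}
We will compare $|U|$ from below with
$$\sigma=e^{-\Phi}\Big(N^{-K}+N^{-\delta/2}\sum_j\zeta_j\one_{\Gamma_j(2)}\Big).$$
Put $h(t)=N(t)^{-1-2\varepsilon}$. Partition each layer $\T^m\times[t_j,t_{j+1}]$ into boxes with sides between $h(t_j)/2$ and $h(t_j)$. The layer contains at most $N_j^{2n}$ boxes.

\begin{prop}\label{pr:thick}
There is $c_1>0$ such that for all small $T$ one can choose $x_{j\alpha}$ and $A_{j\alpha l}$ so that $|U|\ge c_1\sigma$ on at least half of the volume of every box.
\end{prop}

\begin{proof}
Let $Q$ be a box with center $z_Q=(x_Q,t_Q)$. Unless stated otherwise, the functions $N,\Phi,h,\zeta_j,E_j$ are evaluated at $t_Q$. We claim that each of the following statements fails with probability at most $CN^{-2n-2}$.
\begin{itemize}
\item[(A)] $|U(z_Q)|\ge N^{-K}e^{-\Phi}$.
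\item[(B)] If $\zeta_j\ge N^{-K}$ and $x_Q\in\Gamma_j(3)$, then
$$\max_{l<R}N_j^{-l}|\partial_1^lU(z_Q)|\ge N^{-\delta/4}\zeta_je^{-\Phi}.$$
\end{itemize}

For (A), choose $j$ with $|s(t_Q)-j|\le\frac12$. By Lemma \ref{le:block}(i) and Lemma \ref{le:Y}(a), for each $\alpha$ the inequality
$$|H_j(x_Q-x_{j\alpha},t_Q)|\ge cN^{-m}e^{-\Phi}$$
holds with probability at least $N_j^{-\delta/8}$. These events are independent, so one of them occurs except with probability $\exp(-N_j^{\delta/8}/2)$. Given such an $\alpha$, fix all the variables other than $A_{j\alpha0}$. Then (A) fails with conditional probability at most $CN^{m-K}=CN^{-2n-3}$.

For (B) there are at most two indices $j$ to consider. Fix all the translations, and choose $\alpha$ such that $x_Q$ is within $3c_0/N_j$ of $x_{j\alpha}+\Lambda_j$. Fix all the coefficients other than $A_{j\alpha l}$, $0\le l<R$. The vector $(N_j^{-l}\partial_1^lU(z_Q))_{l<R}$ is an affine function of these $R$ coefficients. By Lemma \ref{le:block}(iii), its matrix is $\zeta_jE_j$ times the sum of the matrix from Lemma \ref{le:Y}(b) and an error $O(N^{-2\delta})$. So the inverse matrix has norm at most $Ce^{\Phi}/\zeta_j$. Hence (B) fails with conditional probability at most $CN^{-R\delta/4}\le CN^{-2n-2}$. The claim is proved.

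The probability that (A) or (B) fails for some box is at most
$$C\sum_jN_j^{-2}\le CN_0^{-2}+C\int_0^T\frac{\kappa}{N^2}\,dt=o(1).$$
Fix an outcome for which (A) and (B) hold for all boxes.

On $Q$ the functions $N$ and $e^{-\Phi}$ vary by a factor $1+o(1)$, and $\zeta_j(t)\le2\zeta_j(t_Q)+N^{-K}$ by \eqref{eq:zeta}. If $Q$ contains a point with $x\in\Gamma_j(2)$, then $x_Q\in\Gamma_j(3)$. Also $(Nh)^R=N^{-\delta/4}$. Therefore (A) and (B) give
$$\max_{l<R}h^l|\partial_1^lU(z_Q)|\ge c\sup_Q\sigma .$$
Fix an integer $k\ge R$ with $2\varepsilon k\ge K+2$, and let $\pi$ be the Taylor polynomial of $U$ of degree $k$ at $z_Q$. By \eqref{eq:U},
$$|U-\pi|\le CN^{\delta/4}(Nh)^{k+1}e^{-\Phi}\le CN^{-K-1}e^{-\Phi}=o(1)\,\sigma\quad\text{on }Q.$$
Every polynomial of degree at most $k$ satisfies $|\pi|\ge c\max_\beta h^{|\beta|}|\partial^\beta\pi(z_Q)|$ on at least half of $Q$. This follows by rescaling and compactness, because the zero set of a non-zero polynomial has measure zero. The last three inequalities prove the proposition.
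\end{proof}

\section{Correction to an exact solution.}\label{sec:correction}

In this section we prove Theorem \ref{th:Kato}. Extend $U$, $N$, $\Phi$, $h$, $\zeta_j$, $\sigma$ and the partition into boxes evenly in $t$ to $\Omega=\T^m\times(-T,T)$.

First we remove the corner at $t=0$. For $s(|t|)\le\frac14$, and in particular for $|t|\le2/N_0$, we have $U=e^{-N_0|t|}Z(x)$ with $\Delta_xZ=-N_0^2Z$. Fix a smooth even function $b$ with $b(\tau)=|\tau|$ for $|\tau|\ge1$, and replace $e^{-N_0|t|}$ there by $e^{-b(N_0t)}$. We keep the notation $U$ for the new function, which is smooth in $\Omega$. It differs from the old one by a factor lying between two positive constants. So, after decreasing $c_1$, the set
$$G=\{z\in\Omega:\ |U|\ge c_1\sigma\}$$
contains at least half of every box. Put $V_0(t)=N_0^2(b'^2-b''-1)(N_0t)$. This function is supported in $|t|\le1/N_0$, and $h^2V_0=o(1)$. The function
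$$F=\Delta U-V_0U$$
vanishes for $|t|\le1/N_0$. By \eqref{eq:DU} we have $|F|\le\omega$, where
$$\omega=e^{-\Phi}\Big(N^{-K}+N^{2-2\delta}\sum_j\zeta_j\exp\big(-N_j^{1+\varepsilon}\dist(x,\Gamma_j(1))\big)\Big).$$

We need two properties of $\omega$. First, on any ball $B(z,Ch(z))$ the functions $h$ and $\omega$ vary by a factor $1+o(1)$. Indeed, $N^{1+\varepsilon}h=o(1)$, and by \eqref{eq:zeta} the variation of $\zeta_j$ on the ball is $o(1)(\zeta_j+N^{-K-3})$. Second, outside $\Gamma_j(2)$ the $j$-th exponential is at most $e^{-c_0N_j^\varepsilon}\le N_j^{-K-2}$. Hence
\begin{equation}\label{eq:ratio}
\frac\omega\sigma\le C+N^{2-3\delta/2}\sum_{j:\,\zeta_j(t)\ne0}\one_{\Gamma_j(2)}.
\end{equation}

The next lemma moves the error $F$ to the set $G$, where we can divide by $U$.

\begin{lemma}\label{le:w}
There is $w\in C^1(\Omega)\cap W^{2,2}_{\rm loc}(\Omega)$ such that
\begin{equation}\label{eq:w}
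\Delta w=(V_0+h^{-2}\one_G)w+F,\qquad |w|\le Ch^2\omega .
\end{equation}
\end{lemma}

\begin{proof}
Write $\mathcal K=h^{-2}\one_G$. Suppose that $w$ solves the equation in $\{|t|<t_J\}$ with zero boundary values, and extend it by zero. It is bounded, and by Kato's inequality
$$(\Delta-\mathcal K)|w|\ge-|V_0w|-|F|\quad\text{in }\Omega.$$

Fix $z\in\Omega$ and let $B=B(z,\rho)$ with $\rho=4\sqrt n\,h(z)$. This ball lies in $\Omega$, because $T-|t|=N^{-2\delta}$. The concentric ball of radius $\rho/2$ contains a box. Let $f$ solve $\Delta f=\mathcal Kf$ in $B$ with $f=1$ on $\partial B$. Since $0\le\mathcal K\le C\rho^{-2}$, comparison with a constant potential gives $c\le f\le1$. The Green function $g_B$ of the ball with pole at $z$ is at least $c\rho^{2-n}$ on $B(z,\rho/2)$. Therefore
$$f(z)=1-\int_Bg_B\,\mathcal Kf\le1-\theta$$
with a constant $\theta>0$. By the maximum principle for $\Delta-\mathcal K$,
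$$|w(y)|\le f(y)\sup_B|w|+\frac{\rho^2-|y-z|^2}{2n}\,\sup_B\big(|V_0w|+|F|\big),\qquad y\in B.$$
Taking $y=z$, we get
$$|w(z)|\le(1-\theta+o(1))\sup_B|w|+C\rho^2\sup_B|F| .$$
The number $\mathcal S=\sup_\Omega|w|/(h^2\omega)$ is finite, and $h^2\omega$ varies by a factor $1+o(1)$ on $B$. Hence $\mathcal S\le(1-\theta/2)\mathcal S+C$, and so $\mathcal S\le C$.

The same argument with $F=0$ gives $w=0$. By the Fredholm alternative the Dirichlet problem in $\{|t|<t_J\}$ is solvable for every $J$. The bound for $\mathcal S$ does not depend on $J$, so interior elliptic estimates let us pass to the limit along a subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Kato}]
Put $u=U-w$. By \eqref{eq:ratio} and \eqref{eq:w} we have $|w|\le Ch^2N^2\sigma=o(1)\sigma$. Fix $T$ so small that all the previous statements hold and $|u|\ge c_1\sigma/2$ on $G$. In particular $u\not\equiv0$. We have
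$$\Delta u=V_0u-h^{-2}\one_Gw=Vu,\qquad V:=V_0-h^{-2}\one_G\frac wu,$$
where the last term is zero outside $G$. Since $V_0$ is bounded, \eqref{eq:ratio} gives
\begin{equation}\label{eq:V}
|V|\le C+C\frac\omega\sigma\le C+C\sum_{j:\,\zeta_j(t)\ne0}N_j^{2-3\delta/2}\one_{\Gamma_j(2)} .
\end{equation}

Both $u$ and $\Delta u$ are bounded by $CN^Ce^{-\Phi}$. By the interior gradient estimate on balls of radius $1/N$, so is $\nabla u$. As $|t|\to T$, the function $\Phi$ grows like $N^{1-2\delta}$, so these quantities tend to zero faster than any power of $T-|t|$. Put $u=V=0$ for $T\le|t|\le\pi$. Then $u\in C^1(\T^n)$ and $\Delta u=Vu\in L^\infty(\T^n)$.

It remains to check \eqref{eq:Morrey}. Let $B'\subset\T^m$ be a ball of radius $r\le1$. Counting lattice points, we see that the proportion of $B'$ covered by $\Gamma_j(2)$ is at most
$$CP_j\big(\min(1,(N_jr)^{-m})+L_j^{-m}\big)\le CN_j^{\delta/4}\big((N_jr)^{-(2-\delta)p}+N_j^{-m(1/4-2\delta)}\big).$$
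Here we used $2p<m$. Multiply this by $N_j^{(2-3\delta/2)p}$. The first term becomes at most $Cr^{-(2-\delta)p}$, and the second one is bounded by \eqref{eq:delta}. The sum in \eqref{eq:V} has at most two terms. Hence for every $t$
$$\frac1{|B'|}\int_{B'}|V(x,t)|^p\,dx\le Cr^{-(2-\delta)p}.$$
Integrating in $t$, we obtain \eqref{eq:Morrey} with $\gamma=\delta$.
\end{proof}

\section{From potentials to Ricci curvature.}\label{sec:Ricci}

In this section we prove Theorem \ref{th:Ricci}. Let $n=d-2$, fix $p\in(1,\frac{n-1}8)$, and take $u,V,\gamma$ from Theorem \ref{th:Kato}, with $\gamma<1$. Derivatives without a subscript refer to the flat metric $g_0$ on $\T^n$. We use two known facts.

\begin{itemize}
\item[(F1)] Let a real function $Q$ on $\T^n$ satisfy \eqref{eq:Morrey} with $p=1$ and some $\gamma>0$. Then $-\Delta+Q$, defined by its quadratic form on $H^1$, has discrete spectrum and continuous eigenfunctions. The lowest eigenvalue $\mathcal E(Q)$ is simple and has a strictly positive eigenfunction \cite{AS,Si}.
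\item[(F2)] For $p>1$ and $0<(2-\gamma)p<n$, the class of functions satisfying \eqref{eq:Morrey} is preserved by the Hardy--Littlewood maximal operator $\mathcal M$ and by Calder\'on--Zygmund operators \cite{CF}.
\end{itemize}

Let $\mathcal G=(1-\Delta)^{-1}$. Its kernel $\mathcal G(z-y)$ satisfies $|\nabla^k\mathcal G(z)|\le C|z|^{2-n-k}$. The eigenfunctions in (F1) are H\"older continuous, since each of them is the image under $\mathcal G$ of a function satisfying \eqref{eq:Morrey} with $p=1$.

\textbf{A preliminary change of $V$.} Let $\beta\ge0$ be a smooth function supported in $\{u=0\}$ and positive on a non-empty open set $\mathcal O$. Then $\Delta u=(V+a\beta)u$ for all real $a$. If $u_a,u_{a'}\in H^1$ solve the equations with parameters $a\ne a'$, then $\int\beta u_au_{a'}=0$. The space $L^2(\beta\,dz)$ is separable, so only countably many $a$ admit a solution with $\beta u_a\not\equiv0$. Replacing $V$ by $V+a\beta$ for another $a$, we may assume that
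\begin{equation}\label{eq:all}
\text{every $H^1$ solution of $\Delta f=Vf$ on $\T^n$ vanishes on $\mathcal O$.}
\end{equation}

By (F2) the function
$$W=1+|\nabla^2\mathcal GV|+\mathcal MV$$
satisfies \eqref{eq:Morrey}. The next lemma lets us choose a conformal factor before we know the density.

\begin{lemma}\label{le:major}
Let $\phi$ and $a$ be H\"older continuous functions with $\Delta\phi=(V+a)\phi$. Then $\phi\in W^{2,p}$, and $|\nabla^2\phi|+|\nabla\phi|^2\le CW$ almost everywhere, where $C$ may depend on $\phi$ and $a$.
\end{lemma}

\begin{proof}
We have $\phi=\mathcal G((1-a)\phi)-\mathcal G(V\phi)$. The first term is $C^2$ by the Schauder estimates, and the second one is in $W^{2,p}$. Let $\gamma'$ be a H\"older exponent of $\phi$. For almost every $z$,
$$|\nabla^2\mathcal G(V\phi)-\phi\nabla^2\mathcal GV|(z)\le C\int\frac{|\phi(y)-\phi(z)|}{|z-y|^n}|V(y)|\,dy\le C\int\frac{|V(y)|\,dy}{|z-y|^{n-\gamma'}} .$$
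The last integral is at most $C\mathcal MV(z)$. The integral $\int|z-y|^{2-n}|V(y)|\,dy$ is bounded, so splitting at $|z-y|=r$ gives
$$|\nabla\mathcal G(V\phi)(z)|\le C\int\frac{|V(y)|\,dy}{|z-y|^{n-1}}\le C\big(r\mathcal MV(z)+r^{-1}\big).$$
Take $r=W(z)^{-1/2}$.
\end{proof}

\textbf{A curvature computation.} For smooth functions $\psi$ and $\phi>0$ on $\T^n$ and for $\tau>0$, put
\begin{equation}\label{eq:metric}
g=e^{2\psi}g_0,\qquad f=\phi\,e^{-(n-2)\psi/2},\qquad \hat g=g+\tau^2f^2g_{S^2}\quad\text{on }\T^n\times S^2 .
\end{equation}
The volume density of $\hat g$ is a constant multiple of $e^{2\psi}\phi^2$. On functions of the first factor its Laplacian is
\begin{equation}\label{eq:Lap}
e^{-2\psi}\phi^{-2}\dv(\phi^2\nabla\,\cdot\,).
\end{equation}
The mixed components of $\Ric_{\hat g}$ vanish. Along $S^2$ it equals
$$\big(\tau^{-2}f^{-2}-f^{-1}\Delta_gf-f^{-2}|\nabla f|_g^2\big)\hat g,$$
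which is positive for small $\tau$. Along $\T^n$ it equals $\Ric_g-2f^{-1}\operatorname{Hess}_gf$. Up to terms quadratic in $\nabla\psi$ and $\nabla\log\phi$,
$$\Ric_g=-(n-2)\nabla^2\psi-(\Delta\psi)g_0,\qquad -2f^{-1}\operatorname{Hess}_gf=(n-2)\nabla^2\psi-2\nabla^2\log\phi .$$
The Hessian of $\psi$ cancels. So there is a dimensional constant $C_n>0$ such that along $\T^n$
\begin{equation}\label{eq:Ric}
\Ric_{\hat g}\ge\Big(-\Delta\psi-C_n|\nabla\psi|^2-C_n\frac{|\nabla^2\phi|}{\phi}-C_n\frac{|\nabla\phi|^2}{\phi^2}\Big)g_0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:Ricci}]
Choose $\eta>0$ with $1+\eta\le p$ and $(2-\gamma)(1+\eta)<2$. By H\"older's inequality, (F1) applies to $Q=-W^{1+\eta}$. We obtain a positive H\"older continuous function $\Psi$ with
$$-\Delta\Psi=(W^{1+\eta}+\mathcal E(Q))\Psi .$$
Put $\psi=C_n^{-1}\log\Psi$.

The function $u$ is an eigenfunction of $-\Delta+V$ with eigenvalue zero, and it has zeros. So $\mathcal E(V)<0$. The function $\lambda\mapsto\mathcal E(V+\lambda e^{2\psi})$ is continuous and tends to $+\infty$. Hence there are $\lambda>0$ and a positive H\"older continuous $\phi\in H^1$ with
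$$\Delta\phi=(V+\lambda e^{2\psi})\phi .$$

Let $X$ be $\T^n$ with the distance of the metric $e^{2\psi}g_0$ and the probability measure proportional to $e^{2\psi}\phi^2dz$. The metric is continuous, so the Dirichlet (Cheeger) energy of $X$ is a multiple of $\int|\nabla v|^2\phi^2dz$, with domain $H^1$. Thus the Laplacian of $X$ is \eqref{eq:Lap}. For bounded $v\in H^1$ we have, in the weak sense,
$$\dv(\phi^2\nabla v)+\lambda e^{2\psi}\phi^2v=\phi\,\big(\Delta(\phi v)-V\phi v\big).$$
So $u/\phi$ is a non-zero eigenfunction of $X$ with eigenvalue $\lambda$. Every eigenfunction of $X$ is bounded by the De Giorgi--Nash estimates. By \eqref{eq:all}, all those with eigenvalue $\lambda$ vanish on $\mathcal O$.

Now we approximate $X$. Let $\varrho_i\ge0$ be a smooth approximate identity, and put
$$\phi_i=\phi*\varrho_i,\qquad \Psi_i=\Psi*\varrho_i,\qquad \psi_i=C_n^{-1}\log\Psi_i .$$
Then $\phi_i\to\phi$ and $\psi_i\to\psi$ uniformly. With constants independent of $i$, we have
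$$-\Delta\psi_i-C_n|\nabla\psi_i|^2=-\frac{\Delta\Psi_i}{C_n\Psi_i}\ge c\,W^{1+\eta}*\varrho_i-C .$$
By Lemma \ref{le:major} and Jensen's inequality,
$$\frac{|\nabla^2\phi_i|}{\phi_i}+\frac{|\nabla\phi_i|^2}{\phi_i^2}\le C\,W*\varrho_i .$$
The function $cW^{1+\eta}-C_nCW$ is bounded from below. Hence, for the pair $\psi_i,\phi_i$, the right-hand side of \eqref{eq:Ric} is at least $-C'g_0$, with $C'$ independent of $i$.

Let $M_i$ be $\T^n\times S^2$ with the metric \eqref{eq:metric} built from $\psi_i,\phi_i$, where $\tau=\tau_i\to0$ is so small that the Ricci curvature along $S^2$ is positive. Then the Ricci curvatures of $M_i$ have a common lower bound. The metrics on $\T^n$ and the normalized densities converge uniformly, and the fibers shrink to points. So $M_i\to X$ in the measured Gromov--Hausdorff sense.

Let $\lambda$ be the $k$-th eigenvalue of $X$. Let $\varphi_i$ be a $k$-th eigenfunction of the operator \eqref{eq:Lap} built from $\psi_i,\phi_i$, normalized by $\sup|\varphi_i|=1$. Regarded as a function on $M_i$, it is a Laplace eigenfunction. By the min-max principle its eigenvalue tends to $\lambda$. The functions $\varphi_i$ are bounded in $H^1$ and uniformly H\"older continuous by the De Giorgi--Nash estimates. A subsequence therefore converges uniformly to an eigenfunction of $X$ with eigenvalue $\lambda$, which vanishes on $\mathcal O$. The set $\mathcal O\times S^2\subset M_i$ contains a ball $B_i$ of a fixed radius, and $\sup_{B_i}|\varphi_i|\to0$ along the subsequence.

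Finally, multiplying all the metrics by one large constant makes the Ricci curvature at least $-(d-1)$.
\end{proof}

\section{Nadirashvili's estimate and non-negative Ricci curvature.}

In this section we prove Theorem \ref{th:Nad}. It is independent of the previous ones. Let $s$ be the radial coordinate on $\R^9$ and let $w=1+s^2$. On $\R\times\R^9\times S^1$ consider the complete smooth metric
$$d\tau^2+ds^2+f(s)^2g_{S^8}+b(s)^2d\theta^2,\qquad f=s\,w^{-1/4},\quad b=w^{-1/2}.$$
Its Ricci tensor is diagonal and vanishes on $\partial_\tau$. Its eigenvalues in the directions of $s$ and $\theta$ are
$$-8\frac{f''}f-\frac{b''}b=\frac{13}{w^2},\qquad -\frac{b''}b-8\frac{f'b'}{fb}=\frac{9+2s^2}{w^2}.$$
Along $S^8$ the eigenvalue is $-f''/f+7(1-f'^2)/f^2-f'b'/(fb)$. It is non-negative because $f''\le0$, $0<f'\le1$ and $b'\le0$. So $\Ric\ge0$.

Put $J=f^8b$. The operator $-J^{-1}\partial_s(J\partial_s)+w$ on radial functions in $L^2(J\,ds)$ has discrete spectrum, since $w\to\infty$. Let $\mu^2>1$ be its lowest eigenvalue, $\mu>0$, and let $\phi>0$ be the eigenfunction with $\phi(0)=1$. Thus $(J\phi')'=J(w-\mu^2)\phi$.

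The function $J\phi'$ starts from zero, first decreases and then increases. If it returned to zero, then $\phi$ would eventually increase and would not be in $L^2$. Hence $\phi'<0$ for $s>0$. Since $J'>0$, we get $\phi''\ge s^2\phi/2$ for large $s$. Also $\phi\to0$, so comparison with the supersolution $e^{-s^2/4}$ gives $\phi\le Ce^{-s^2/4}$.

Since $b^{-2}=w$, the function
$$h=e^{\mu\tau}\phi(s)\cos\theta-1$$
is harmonic. It vanishes at the point $o$ where $\tau=s=\theta=0$. On its zero set $\partial_\tau h=\mu$, so this set is a smooth hypersurface. In $B(o,\rho)$ we have $|\tau|\le\rho$, and $h=0$ forces $\phi(s)\ge e^{-\mu\rho}$. Therefore $s\le C\sqrt\rho$ at all zeros in the ball.

The zero set is invariant under rotations of $S^8$. It meets each $\tau$-line and each $s$-ray at most once, and each $\theta$-circle at most twice. Bounding the unit normal by the sum of its three components, and using $f\le\sqrt s$ and $b\le1$, we obtain for $\rho\ge1$
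$$H^{10}(\{h=0\}\cap B(o,\rho))\le C(1+\rho)\int_0^{C\sqrt\rho}s^4\,ds+C\rho\max_{s\le C\sqrt\rho}s^4\le C\rho^{7/2}.$$
On the other hand, for large $\rho$ the ball contains the set $\{|\tau|\le\rho/4,\ s\le\rho/4\}$, and $J\ge cs^3$ for $s\ge1$. Hence $\Vol B(o,\rho)\ge c\rho^5$ for $\rho\ge1$, and Theorem \ref{th:Nad} follows. \qed

\end{document}
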